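\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\ov}{\overline}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\renewcommand{\k}{{\mathbf{k}}}

\title{A linear bound for the Schmidt rank over perfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

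\begin{document}
\begin{abstract}
Let $\k$ be a perfect field, finite or infinite, of any characteristic. We prove that the Schmidt rank (strength) of a form of degree $d$ over $\k$ is at most $\kappa_d$ times its Schmidt rank over $\ov{\k}$, where $\kappa_d$ depends only on $d$. If $\k$ is infinite and has Tsen's property $T_s$, for example if it is a complex function field in $s$ variables, we show that the factor $d^{s+2}$ suffices.
\end{abstract}

\maketitle

\section{Introduction}

The {\it Schmidt rank}, or {\it strength}, $\rk^S_\k(f)$ of a form $f$ of degree $d\ge 2$ over a field $\k$ is the least $r$ for which $f=g_1h_1+\ldots+g_rh_r$ with forms $g_i,h_i$ of positive degrees over $\k$. It can drop when $\k$ is replaced by an algebraic closure $\ov{\k}$. The conjecture of Adiprasito, Kazhdan and Ziegler \cite{AKZ}, in the form recorded in \cite{KP}, predicts that
\begin{equation}\label{conj-eq}
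\rk^S_\k(f)\le \kappa_d\cdot \rk^S_{\ov{\k}}(f)
\end{equation}
with $\kappa_d$ depending only on $d$. Some hypothesis on $\k$ is needed (see \cite[Ex.\ 1.2]{BDS}). For instance, the quadric $\sum_i t_ix_i^2$ has Schmidt rank $n$ over $\F_2(t_1,\ldots,t_n)$ and becomes a square over the algebraic closure.

Kazhdan and Polishchuk \cite{KP} proved that for quartics over perfect fields of characteristic $\neq 2$, the rank $\rk^S_\k(f)$ is bounded by some function of $\rk^S_{\ov{\k}}(f)$. Bik, Draisma and Snowden \cite{BDS} obtained such a function, which is not explicit, in all degrees and characteristics.

Much more is known when the characteristic is $0$ or $>d$. Polynomial bounds were proved in \cite{LZ} and \cite{BDLZ}. Baily and Lampert \cite{BL} proved a linear bound over infinite fields, with a constant depending on the transcendence degree of $\k$. Chen and Ye removed this dependence for infinite perfect fields \cite{CY2}, and their recent work \cite{CY3}, combined with \cite{BL}, gives \eqref{conj-eq} over finite fields of characteristic $>d$. These linear bounds are deduced from results on the multilinear form associated with $f$. This step needs $d!$ to be invertible, and it loses a factor exponential in $d$.

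We work with the polynomial itself, and prove the conjecture for all perfect fields.

\medskip

\noindent
{\bf Theorem A}. {\it For every $d\ge 2$ there is a constant $\kappa_d$ such that \eqref{conj-eq} holds for every perfect field $\k$ and every form $f$ of degree $d$ over $\k$. If $\k$ is infinite, one can take $\kappa_d=2d^d$.}

\medskip

In particular, the theorem covers $\F_2$ in every degree, and the characteristic is allowed to divide $d$. Let $c(f)$ be the codimension of the critical locus of $f$, also called its Birch rank. Theorem A and Corollary \ref{germ-cor} below give
$$\tfrac12\, c(f)\le \rk^S_\k(f)\le \kappa_d\cdot\bigl((d-1)c(f)+1\bigr)$$
over every perfect field.

Our second result gives a constant polynomial in $d$ for a large class of fields. A field has {\it property $T_s$} if any forms of positive degrees $d_1,\ldots,d_N$ in more than $\sum_i d_i^s$ variables have a nontrivial common zero in it. By Tsen's theorem \cite[Ch.\ 27]{Lo}, this holds for fields of transcendence degree $\le s$ over an algebraically closed field, and for fields of transcendence degree $\le s-1$ over a finite field.

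\medskip

\noindent
{\bf Theorem B}. {\it Let $\k$ be an infinite perfect field with property $T_s$, where $s\ge 1$. Then every form $f$ of degree $d\ge 2$ over $\k$ satisfies
$$\rk^S_\k(f)\le d^{s+2}\cdot\rk^S_{\ov{\k}}(f).$$}

Thus over $\mathbb{C}(t)$ the best constant is at most $d^3$. It is at least $d$ when $d$ is prime (Remark \ref{norm-rem}). We do not know whether a polynomial constant works for all perfect fields. For finite fields our proof gives a constant that grows very rapidly with $d$, and in characteristic $0$ or $>d$ we do not claim that Theorem A improves the constants of \cite{CY2,CY3}.

The proofs start from two known ideas. The first, due to Kazhdan, Lampert and Polishchuk \cite{KLP}, is that Taylor expansion at a smooth $\k$-point of a subvariety of the critical locus gives a short decomposition of $f$ over $\k$. The second is interpolation, which Chen and Ye used for tensors \cite{CY1,CY2}, and which for curves over finite fields goes back to \cite{CC}. It turns a decomposition of $f$ over $\ov{\k}$ into a decomposition over $\k$ of a direct sum $f(x_1)+\ldots+f(x_m)$, at a bounded cost per summand. Over a $T_s$-field this produces many rational critical points of $f$, and Theorem B follows.

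Over a general infinite field $f$ may have no nonzero rational critical point. We then perturb the direct sum by terms of lower degree, and use a sequence of degenerations to remove the terms that mix different summands.

Over a finite field rational critical points are plentiful, but they may all be singular points of the critical locus. We prove a regularity statement, in the spirit of \cite{GT} and \cite{AH} but with linear bounds, which finds a rational point where a suitable Jacobian has almost full rank. This splits off a form of controlled Schmidt rank and halves $c(f)$. The strategy of iterating such a partial decomposition was proposed for tensors by Moshkovitz and Zhu \cite{MZ} and carried out in \cite{CY3}. We do not use the results of \cite{CY2,CY3}.

\section{Preliminaries}

Throughout, $\k$ is a perfect field of characteristic $p\ge 0$ and $V$ is a $\k$-vector space of dimension $n$. Dimensions and irreducible components are taken over $\ov{\k}$. Generators of homogeneous ideals are always forms of positive degree.

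For a polynomial or a power series $w$, we write $w_e$ for its homogeneous component of degree $e$ and $\na w$ for its differential. For a space $W$ of polynomials, $Z(W)$ is its zero set, $W_e=\{w_e : w\in W\}$, and $\na W(x)$ is the span of the covectors $\na w(x)$, $w\in W$. For $e\ge 1$ and $W\sub\k[V]_e$ we set
$$h(W)=\codim_V Z(W),\qquad \rho(W)=\codim_{W\times V}\{(w,x) : \na w(x)=0\}.$$

Let $\Pi_e\sub \k[V]_e$ be the space of forms with zero differential. Since $\k$ is perfect, it consists of the $p$th powers if $p>0$ divides $e$, and is zero otherwise. So its elements have Schmidt rank $\le 1$.

If $f=\sum_{i=1}^r g_ih_i$ then $\na f$ vanishes wherever all the $g_i$ and $h_i$ do. Hence $c(f)\le 2\rk^S_{\ov{\k}}(f)$. Also, for a finite extension $\k'/\k$, expanding the $g_i$ in a $\k$-basis of $\k'$ gives
\begin{equation}\label{ext-eq}
\rk^S_\k(f)\le [\k':\k]\cdot\rk^S_{\k'}(f).
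\end{equation}

\subsection{Restriction to smooth germs}

\begin{definition}
A {\it germ of codimension $s$} at a point $a\in V(\k)$ is a smooth formal $\k$-subscheme $Y$ of codimension $s$ in the completion of $V$ at $a$.
\end{definition}

Choose linear coordinates $(z,y)$ on $V$, with $y\in\k^s$, in which the tangent space of $Y$ is $y=0$. Then $Y$ is parametrized by $z\mapsto a+(z,\psi(z))$, where $\psi=\psi_2+\psi_3+\ldots$ is an $s$-tuple of power series. For a polynomial $w$ we set
$$w|_Y=w\bigl(a+(z,\psi(z))\bigr)\in\k[[z]],$$
and we view the components of this series as forms on $V$. For $e\ge 2$, let $\fa_e(Y)$ be the ideal generated by the entries of $y,\psi_2,\ldots,\psi_{e-1}$. These are $(e-1)s$ forms of degrees $<e$.

The next lemma and its corollary are a version of the argument of \cite{KLP}.

\begin{lemma}\label{taylor-lem}
Let $w$ be a polynomial of degree $\le e$, where $e\ge 2$. Then
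$$(w|_Y)_e\equiv w_e+\na w(a)(0,\psi_e) \mod \fa_e(Y).$$
\end{lemma}

\begin{proof}
Write $w(a+x)=v_0+\ldots+v_e$ with $v_l$ homogeneous of degree $l$, so that $v_1=\na w(a)$ and $v_e=w_e$. Substitute $x=(z,\psi(z))$ and take the component of degree $e$. The form $v_1$ contributes $v_1(0,\psi_e)$. For $l\ge 2$, a term of degree $e$ coming from $v_l$ can involve $\psi_j$ only with $j<e$. The remaining terms add up to $w_e(z,0)$, which is congruent to $w_e$ modulo $(y)$.
\end{proof}

\begin{cor}\label{germ-cor}
(i) Let $P$ be a polynomial of degree $\le d$, where $d\ge2$, all of whose partial derivatives vanish on a germ of codimension $s$. Then $\rk^S_\k(P_d)\le (d-1)s+1$. In particular, $\rk^S_{\ov{\k}}(f)\le (d-1)c(f)+1$.

\noindent
(ii) Any subspace $W\sub\k[V]_e$ lies in an ideal of $\ov{\k}[V]$ generated by at most $e\cdot h(W)$ forms of degrees $\le e$.
\end{cor}

\begin{proof}
(i) Let $Y$ be the germ. The series $P|_Y$ has zero differential, so $(P|_Y)_d\in\Pi_d$. By Lemma \ref{taylor-lem}, $P_d-(P|_Y)_d\in\fa_d(Y)$. For the last assertion, work over $\ov{\k}$ at a smooth point of a largest component of the reduced critical locus.

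\noindent
(ii) The case $e=1$ is clear. For $e\ge 2$, let $Y$ be the germ at a smooth $\ov{\k}$-point of a largest component of $Z(W)$. By Lemma \ref{taylor-lem}, $W\sub (y,\psi_2,\ldots,\psi_e)$.
\end{proof}

\begin{lemma}\label{height-lem}
Let $\fb\sub\ov{\k}[[z]]$ be a proper ideal of height $\le b$, and let $e\ge1$. Then the common zero set of the forms $u_e$, $u\in\fb$, has codimension $\le eb$.
\end{lemma}

\begin{proof}
Choose distinct nonzero scalars $t_1,\ldots,t_e$, and let $\fb'$ be generated by the series $u(t_iz)$ with $u\in\fb$ and $1\le i\le e$. Height is subadditive on sums of proper ideals in a regular local ring, so $\fb'$ has height $\le eb$. By Vandermonde, a linear combination of the $u(t_iz)$ equals $u_e$ plus terms of higher degree. So every $u_e$ lies in the ideal of initial forms of $\fb'$, which has the same height as $\fb'$.
\end{proof}

\subsection{Descent for direct sums}

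We write points of $V^m$ as $(x_1,\ldots,x_m)$ with $x_j\in V$.

\begin{prop}\label{sum-prop}
Assume that $\k$ is infinite, or that $|\k|$ is a square $\ge 9$. Let $W\sub\k[V]_e$ be contained in the ideal generated by forms $g_1,\ldots,g_r\in\ov{\k}[V]$. Then there are integers $m,N\ge 1$ and forms $g_{i\nu}\in\k[V^m]$ of degrees $\deg g_i$, where $1\le i\le r$ and $1\le\nu\le N$, such that
$$w(x_j)\in (g_{i\nu})_{i,\nu}\quad\text{for all } w\in W \text{ and } 1\le j\le m.$$
Moreover, $N\le em$ if $\k$ is infinite, and $N\le 8em$ if $\k$ is finite.
\end{prop}

\begin{proof}
Let $\k'/\k$ be a finite extension over which the $g_i$ are defined. We will choose a smooth projective curve $X$ over $\k$, distinct points $P_1,\ldots,P_m\in X(\k)$, a closed point $Q$ of degree $N$ with $\k'\sub\k(Q)$, and a divisor $D$ supported away from these points, such that
\begin{enumerate}
\item[(a)] evaluation at the $P_j$ maps $H^0(X,D)$ onto $\k^m$;
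\item[(b)] $e\deg D<N$.
\end{enumerate}

If $\k$ is infinite, take $X=\mathbb{P}^1$ and let $Q\in\mathbb{A}^1$ be given by a primitive element of $\k'/\k$. Put $N=[\k':\k]$, $m=\lceil N/e\rceil$ and $D=(m-1)\infty$, and take any distinct $P_j\in\mathbb{A}^1(\k)$.

If $|\k|=q$ is a square, there are curves over $\k$ with genus $g\to\infty$ and $|X(\k)|/g\to\sqrt{q}-1$ (see \cite[Ch.\ 7]{St}). As $q\ge 9$, we can choose $X$ with $m:=|X(\k)|\ge\max(g,[\k':\k])$. Let $N$ be a multiple of $[\k':\k]$ between $(3e+4)m$ and $(3e+5)m$. Since $N\ge 4g+3$, there is a closed point $Q$ of degree $N$ \cite[Cor.\ 5.2.10]{St}. Take $D$ of degree $m+2g-1<3m$, supported away from $X(\k)$ and $Q$. Then (b) holds, and (a) follows from Riemann--Roch.

By (a), there is a $\k$-linear map $u:V^m\to V\ot H^0(X,D)$ with $u(x)(P_j)=x_j$. By (b), evaluation at $Q$ is injective on $H^0(X,eD)$. So evaluation at $P_j$ on this space factors through a $\k$-linear map $\pi_j:\k(Q)\to\k$. We obtain identities of polynomials on $V^m$,
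$$w(x_j)=\pi_j\bigl(w(u(x)(Q))\bigr).$$
Now write $w=\sum_i g_ih_i$ over $\k'$, and let $g_{i\nu}(x)$ be the coordinates of $g_i(u(x)(Q))$ in a $\k$-basis of $\k(Q)$.
\end{proof}

\subsection{Counting points}

In this subsection $\k=\F_q$.

\begin{lemma}\label{bezout-lem}
Let $X\sub V$ be cut out by polynomials of degrees $\le e$, and let $q\ge 2e$. For any real $s\ge 0$, at most $2(e/q)^sq^n$ points of $V(\k)$ lie on irreducible components of $X$ of codimension $\ge s$.
\end{lemma}

\begin{proof}
The components of $X$ of codimension $j$ are among the components of the zero set of $j$ general linear combinations of the equations. By B\'ezout's inequality \cite[Ex.\ 12.3.1]{F}, their degrees add up to at most $e^j$. An affine variety over $\ov{\k}$ of degree $\de$ and dimension $l$ contains at most $\de q^l$ points of $V(\k)$ (see \cite{LR}). It remains to sum $e^jq^{n-j}$ over $j\ge s$.
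\end{proof}

\begin{lemma}\label{warning-lem}
Let $q\ge 9$ be a square. For any $W\sub\k[V]_e$, the set $Z(W)$ has at least $q^{n-8e^3h(W)}$ rational points.
\end{lemma}

\begin{proof}
By Corollary \ref{germ-cor}(ii) and Proposition \ref{sum-prop}, for some $m$ the set $Z(W)^m$ contains the zero set of at most $8e^2h(W)m$ forms over $\k$ of degrees $\le e$. Warning's second theorem \cite{W} says that polynomials of degrees $d_i$ in $l$ variables over $\F_q$ that have a common zero in $\F_q^l$ have at least $q^{l-\sum d_i}$ of them. Hence $|Z(W)(\k)|^m\ge q^{nm-8e^3h(W)m}$.
\end{proof}

\section{Schmidt rank over infinite fields}

In this section $\k$ is infinite, $f\neq 0$ is a form of degree $d\ge2$ on $V$, and
$$f=\sum_{i=1}^r g_ih_i,\qquad r=\rk^S_{\ov{\k}}(f),$$
is a shortest decomposition over $\ov{\k}$.

\subsection{Case of $T_s$-fields}

\begin{proof}[Proof of Theorem B]
Let $W\sub\k[V]_{d-1}$ be spanned by the partial derivatives of $f$. It lies in the ideal generated by the $g_i$ and $h_i$. By Proposition \ref{sum-prop}, $Z(W)^m$ contains the zero set of a system of forms over $\k$, and the sum of the $s$th powers of their degrees is
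$$N\sum_{i=1}^r\bigl((\deg g_i)^s+(\deg h_i)^s\bigr)\le (d-1)m\cdot rd^s.$$

Let $Z'$ be the Zariski closure of $Z(W)(\k)$. It is a cone, say of codimension $\sigma$. Since $\k$ is infinite, there is a $\k$-subspace of $V^m$ of dimension $m\sigma$ that meets $(Z')^m$ only at the origin. Our system has no nontrivial rational zero in this subspace, so property $T_s$ gives $\sigma\le (d-1)d^sr$.

Rational points are dense in $Z'$, so $Z'$ has a smooth $\k$-point at which its codimension is $\sigma$. By Corollary \ref{germ-cor}(i),
$$\rk^S_\k(f)\le (d-1)^2d^sr+1\le d^{s+2}r.\qedhere$$
\end{proof}

\begin{remark}\label{norm-rem}
Let $d$ be prime, and let $f$ be the norm form of an extension $\k'/\k$ of degree $d$. Then $\rk^S_{\ov{\k}}(f)=1$ and $\rk^S_\k(f)=d$. Indeed, suppose that $f$ lies in the ideal generated by $d-1$ forms of degrees $<d$. The intersection product of the corresponding hypersurfaces in $\mathbb{P}^{d-1}$ is a zero-cycle of degree prime to $d$ supported on $f=0$. So $f$ has a nontrivial zero over an extension $\k''$ of degree prime to $d$. This is impossible, because $\k'\ot_\k\k''$ is a field.
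\end{remark}

\subsection{Separating the variables}

\begin{lemma}\label{fiber-lem}
For any polynomial map $\Phi:V\to\mathbb{A}^N$ over $\k$ there is a point $a\in V(\k)$ at which the reduced fiber of $\Phi$ through $a$ is smooth. In particular, $\Phi$ is constant on a germ of codimension $\le N$ at $a$.
\end{lemma}

\begin{proof}
Let $T$ be the closure of the image. Over some finite purely inseparable extension of $\k(T)$, the reduced generic fiber is geometrically reduced, hence generically smooth. Spreading out, we get a dense open subset $T_0\sub T$ and a finite radicial surjection $T'\to T_0$ such that $(V\times_TT')_{\rm red}\to T'$ is smooth on a dense open subset. The projection of $(V\times_TT')_{\rm red}$ to $\Phi^{-1}(T_0)$ is a homeomorphism and preserves the supports of geometric fibers. So the reduced geometric fiber through $a$ is smooth at $a$ for all $a$ in a dense open subset of $V$. This subset has a $\k$-point. Since $\k$ is perfect, passing to the reduced scheme commutes with extension of scalars.
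\end{proof}

\begin{definition}
Let $1\le l\le d-1$. A polynomial $P$ on $V^m$ has {\it type $(l,s)$} if its partial derivatives vanish on a germ of codimension $\le s$, and
$$P=U^1(x_1)+\ldots+U^m(x_m)+Q(x_1,\ldots,x_m),$$
where $\deg Q\le l$ and each $U^j$ has degree $d$ and top component $f$.
\end{definition}

\begin{prop}\label{separate-prop}
If there is a polynomial of type $(l,s)$ on $V^m$ with $l\ge 2$, then there is one of type $(l-1,(d-1)s)$.
\end{prop}

\begin{proof}
Let $P$ have type $(l,s)$. Translations preserve the type, so we may assume that the germ is at the origin and is given by $y=\psi(z)$. Apply Lemma \ref{fiber-lem} to the map $z\mapsto(\psi_2(z),\ldots,\psi_{d-1}(z))$. We get a rational point $\xi$ such that the equations
\begin{equation}\label{new-germ-eq}
y=0,\qquad \psi_\nu(z)=\psi_\nu(\xi)\quad (2\le\nu\le d-1)
\end{equation}
hold on a germ of codimension $\le (d-1)s$ at $(\xi,0)$. Put $\gamma(t)=(0,\psi(t\xi))$, and let $P'(x)$ be the coefficient of $t^d$ in $P(tx+\gamma(t))$.

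The series $\gamma(t)$ is divisible by $t^2$ and does not depend on $x$. A form $v$ of degree $i$ is therefore sent to $t^iv(x)$ plus terms of degree $<i$ in $x$. So the contribution of $Q$ to $P'$ has degree $\le l-1$, because $l<d$. The contribution of $U^j$ depends only on $x_j$ and has top component $f(x_j)$.

A partial derivative $\partial P'$ is the coefficient of $t^{d-1}$ in $(\partial P)(tx+\gamma(t))$. By assumption, $\partial P$ lies in the ideal of the power series ring generated by the entries of $y-\psi(z)$. Our substitution sends this tuple to
$$ty-\sum_{\nu\ge 2}t^\nu\bigl(\psi_\nu(z)-\psi_\nu(\xi)\bigr).$$
Hence $\partial P'$ lies in the ideal of the equations \eqref{new-germ-eq}, and so it vanishes on the new germ.
\end{proof}

\subsection{Proof of Theorem A for infinite fields}

Apply Proposition \ref{sum-prop} to $W=\k f$ and the forms $g_1,\ldots,g_r$. For some $m$ we get a decomposition over $\k$,
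$$f(x_1)+\ldots+f(x_m)=\sum_{i=1}^R G_iH_i,\qquad R\le dmr,$$
with forms $G_i,H_i$ of positive degrees. By Lemma \ref{fiber-lem}, all the $G_i$ and $H_i$ are constant on a germ of codimension $\le 2R$ at some rational point $a$. So the polynomial
$$\sum_{i=1}^R\bigl(G_i-G_i(a)\bigr)\bigl(H_i-H_i(a)\bigr)$$
has type $(d-1,2R)$. Applying Proposition \ref{separate-prop} $d-2$ times, we obtain a polynomial $P$ of type $(1,s)$ with $s=2R(d-1)^{d-2}$. Terms of degree $\le 1$ do not mix the summands, so we can write $P=\sum_j U^j(x_j)$ with $(U^j)_d=f$.

Let $Y$ be a germ of codimension $\le s$ on which $\na P$ vanishes, and let $T$ be its tangent space. Let $T_j\sub V$ be the projection to the $j$th factor of $T\cap\{x_1=\ldots=x_{j-1}=0\}$. Then $\sum_j\dim T_j=\dim T$, so some $T_j$ has codimension $\le s/m$ in $V$. Choose a smooth formal subscheme of $Y$ whose tangent space projects isomorphically onto $T_j$. It projects isomorphically onto a germ in $V$, and $\na U^j$ vanishes on this germ. Corollary \ref{germ-cor}(i) now gives
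$$\rk^S_\k(f)\le (d-1)\frac{s}{m}+1\le 2d(d-1)^{d-1}r+1\le 2d^dr.\eqno\qed$$

\section{Schmidt rank over finite fields}

\subsection{Regular systems on dense sets}

Until the last paragraph of this section, $\k=\F_q$ with $q$ a square. Let $c\ge 1$ be a real number. We call a set $E\sub V(\k)$ {\it $K$-dense} if $|E|\ge q^{n-Kc}$.

The statements below involve a degree $e$ and real parameters $K,\eps>0$. A {\it constant} is a number depending only on these parameters, and not on $q$, $V$, $c$ or the polynomials. We write $O(c)$ for a quantity bounded by a constant times $c$, and call a set {\it dense} if it is $K'$-dense for a constant $K'$. We always assume that $q$ is larger than a suitable constant. Every iteration that changes the constants will have a constant number of rounds.

We will use two remarks. The first is the pigeonhole principle. The second follows from Lemma \ref{bezout-lem}, since every component of $Z(L)$ through $x$ has codimension $\ge\dim\na L(x)$.
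\begin{enumerate}
\item[(D1)] Given $O(c)$ polynomials, any dense set has a dense subset on which they are all constant. The same holds for a function with nonnegative integer values bounded by $O(c)$.
\item[(D2)] If a space $L$ of polynomials of degrees $\le e$ vanishes on a dense set $E$, then $Z(L)$ has a component of codimension $O(c)$, and $\dim\na L(x)=O(c)$ for at least half of the points $x\in E$.
\end{enumerate}

Here is the main step of the proof. The polynomials in it need not be homogeneous.

\begin{prop}\label{reg-prop}
Let $W$ be a space of polynomials of degrees $\le e$ vanishing on a $K$-dense set $E$. Then there are a dense subset $E'\sub E$ and a space $L$ of polynomials of degrees $\le e$ vanishing on $E'$, such that $\dim L=O(c)$, $W\sub (L)$, and
$$\dim\na L(x)\ge\dim L-\eps c\quad\text{for all } x\in E'.$$
\end{prop}

We use induction on $e$. For $e=1$ we can take $L=W$ and $E'=E$. In the next two subsections we fix $e\ge 2$ and assume the proposition in all smaller degrees, for all $K$ and $\eps$.

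\subsection{Systems with Jacobian of small rank}

\begin{lemma}\label{step-lem}
Let $W$ and $L$ be spaces of polynomials of degrees $\le e$ and $\le e-1$ respectively, and let $E$ be a $K$-dense set on which $L$ vanishes. Assume that $0\le r\le Kc$ and
$$\dim\na(W+L)(x)-\dim\na L(x)\le r\quad\text{for all } x\in E.$$
Then $W_e\sub\fa+W'$, where $W'\sub\k[V]_e$ is a subspace with $\rho(W')\le\eps c$, and the ideal $\fa$ is generated by at most $r$ forms of degree $e$ and $O(c)$ forms of smaller degrees.
\end{lemma}

\begin{proof}
Put $\de=\eps/(4e)$. We use induction on $\lfloor r/(\de c)\rfloor$. The depth of this induction is at most the initial value of $K/\de$, so we may enlarge $K$ at each stage. Set $W^+=W+L$. By (D1) and (D2), after shrinking $E$ and enlarging $K$ we may assume that $\dim\na W^+(x)$ takes a single value $t\le Kc$ on $E$.

\medskip

\noindent
{\bf Step 1. Bounding the rank by equations of smaller degree.}
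Let $s=\lceil (K+1)/\de\rceil$, and consider
$$\mathcal{X}=\{(x,\la_1,\ldots,\la_s)\in V\times (W^+)^s : \na\la_1(x)=\ldots=\na\la_s(x)=0\}.$$
It is cut out by polynomials of degrees $\le e$ in an affine space, say of dimension $n'$. It has at least $q^{n'-Kc-st}$ rational points with $x\in E$.

Call a component of $\mathcal{X}$ {\it bad} if $\dim\na W^+(x)>t+\de c$ at one of its points, and hence on a dense open subset of it. Looking at the fibers over $V$, we see that a bad component has codimension at least $\sigma:=st+(K+1)c$. By Lemma \ref{bezout-lem}, the bad components contain at most
$$2e^{\sigma}q^{-c}\cdot q^{n'-Kc-st}\le\tfrac12\, q^{n'-Kc-st}$$
rational points. The last inequality holds for $q$ larger than a constant, because $\sigma=O(c)$ and $c\ge1$.

Averaging over $(W^+)^s$, we find $\la_1,\ldots,\la_s\in W^+$ and a dense set $E_1\sub E$ such that for $a\in E_1$ the point $(a,\la_1,\ldots,\la_s)$ lies on $\mathcal{X}$ and on no bad component. Let $X\sub V$ be the common critical locus of the $\la_j$. Then $E_1\sub X$, and
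\begin{equation}\label{rank-eq}
\dim\na W^+(x)\le t+\de c\quad\text{on a Zariski neighborhood of $E_1$ in $X$.}
\end{equation}

\medskip

\noindent
{\bf Step 2. Choosing a germ.}
Apply Proposition \ref{reg-prop} in degree $e-1$, with $\de$ in place of $\eps$, to the set $E_1$ and the span of $L$ and the partial derivatives of the $\la_j$. We get a space $L'$ and a dense set $E_2\sub E_1$. Note that $Z(L')\sub X$, and that $\na L(x)\sub\na L'(x)$ for $x\in Z(L')$. Hence
$$r'(x):=\dim\na(W+L')(x)-\dim\na L'(x)$$
is at most $r$ on $E_2$. If $r'(x)\le r-\de c$ on all of $E_2$, we conclude by the induction assumption, applied to $W$, $L'$ and $E_2$. So we may fix a point $a\in E_2$ with $r'(a)>r-\de c$.

Choose a subspace $L''\sub L'$ that maps isomorphically onto $\na L'(a)$. Its codimension in $L'$ is at most $\de c$. Let
$$W^0=\{w\in W : \na w(a)\in\na L'(a)\},$$
and let $W''$ be a complement to $W^0$ in $W$, so that $\dim W''=r'(a)$. The scheme $\widetilde{Y}$ defined by the equations $g(x)=g(a)$, $g\in L''+W''$, is smooth at $a$ of codimension $O(c)$. Let $Y$ be its germ at $a$.

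For $w\in W^0$ choose $g\in L''$ with $\na(w-g)(a)=0$. Since $g_e=0$ and $g|_Y=0$, Lemma \ref{taylor-lem} gives $w_e\equiv(w|_Y)_e$ modulo $\fa_e(Y)$. Therefore $W_e\sub\fa+W'$, where
$$\fa=\fa_e(Y)+(W''_e),\qquad W'=\{(w|_Y)_e : w\in W\}.$$
The ideal $\fa$ has generators of the required kind.

\medskip

\noindent
{\bf Step 3. Estimating $\rho(W')$.}
Let $Z$ be an irreducible component of $\widetilde{Y}\cap Z(L')$ through $a$. Near $a$, its codimension in $\widetilde{Y}$ is at most $\de c$. For $x\in Z$ near $a$, consider the subspace
$$M(x)=\na L(x)+\na W''(x)\sub\na W^+(x).$$
By semicontinuity,
$$\dim M(x)\ge\dim M(a)=\dim\na L(a)+r'(a)>(t-r)+(r-\de c)=t-\de c.$$
So by \eqref{rank-eq}, $M(x)$ has codimension $\le 2\de c$ in $\na W^+(x)$. The covectors in $\na W''(x)$ and $\na L''(x)$ vanish on $T_x\widetilde{Y}$, and $\na L(x)\sub\na L'(x)$. So the restriction of $M(x)$ to $T_x\widetilde{Y}$ has dimension $\le\de c$. It follows that the restriction of $\na W(x)$ to $T_x\widetilde{Y}$ has dimension $\le 3\de c$.

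Thus the locus of $(w,x)\in W\times\widetilde{Y}$ where $\na w(x)$ vanishes on $T_x\widetilde{Y}$ contains a vector bundle of rank $\ge\dim W-3\de c$ over a dense open subset of $Z$. The closure of this bundle contains $(0,a)$. Hence the series $\partial(w|_Y)/\partial z_i$, regarded as power series in $w$ and $z$, generate a proper ideal of height $\le 4\de c$. Their components of total degree $e$ are the forms $\partial(w|_Y)_e/\partial z_i$. By Lemma \ref{height-lem}, $\rho(W')\le 4e\de c=\eps c$.
\end{proof}

\begin{cor}\label{ideal-cor}
There is a number $C\ge1$ depending only on $e$ such that, for $q$ large in terms of $e$, every subspace $W\sub\k[V]_e$ has the following properties.

\noindent
(i) $W\sub\Pi_e+\fa$ for an ideal $\fa$ generated by at most $C\rho(W)$ forms of degrees $\le e$.

\noindent
(ii) $W$ lies in an ideal generated by at most $Ch(W)$ forms of degrees $\le e$.
\end{cor}

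\begin{proof}
(i) If $\rho(W)=0$ then $W\sub\Pi_e$. Otherwise put $c=\rho(W)$. The equations $\na w(x)=0$ are forms of degree $e$ on $W\oplus V$, so Lemma \ref{warning-lem} gives
$$\sum_{x\in V(\k)}q^{-\dim\na W(x)}\ge q^{n-8e^3c}.$$
Hence the set of $x$ with $\dim\na W(x)\le(8e^3+1)c$ is $(8e^3+1)$-dense. Lemma \ref{step-lem}, with $L=0$ and $\eps=1/2$, gives $W\sub\fa+W'$, where $\fa$ has $O(c)$ generators and $\rho(W')\le c/2$. We repeat this with $W'$, using $\rho(W')$ as the new value of $c$, until $\rho$ becomes $0$. The constants are the same in every round, so the numbers of generators are bounded by a geometric series.

\noindent
(ii) At a smooth point $x$ of a largest component of $Z(W)$ we have $\dim\na W(x)\le h(W)$. Hence $\rho(W)\le 2h(W)$. Take $\fa$ as in (i). If $\Pi_e=0$ we are done. Otherwise consider the subspace
$$U=\{u\in\k[V]_{e/p} : u^p\in W+\fa\}.$$
It vanishes on $Z(W)\cap Z(\fa)$, so $h(U)\le(1+2C)h(W)$. Assertion (ii) is clear in degree $1$, so by induction on the degree it applies to $U$. Since $W\sub\fa+(U)$, the result follows after enlarging $C$.
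\end{proof}

\subsection{Proof of Proposition \ref{reg-prop}}

We start with an observation. Suppose that $W_e$ lies in an ideal generated by $O(c)$ forms $v_i$ of degrees $\le e$, at most $r$ of which have degree $e$. By (D1), each $v_i$ takes a constant value $\alpha_i$ on a dense subset $E_1\sub E$. Every $w\in W$ is then the sum of an element of the ideal $(v_i-\alpha_i)_i$ and a polynomial of degree $<e$. The latter necessarily vanishes on $E_1$. So we may replace $E$ by $E_1$, and $W$ by the span of the $v_i-\alpha_i$ and all polynomials of degree $<e$ vanishing on $E_1$. After this replacement $\dim W_e\le r$.

By (D2), $Z(W)$ has a component of codimension $O(c)$. The forms in $W_e$ vanish on its cone at infinity, so $h(W_e)=O(c)$. By Corollary \ref{ideal-cor}(ii) and the observation, we may assume that $r:=\dim W_e=O(c)$. We will show that either the conclusion of the proposition holds, or a further replacement decreases $r$ by at least $\eps c/4$. The second case can occur only a constant number of times, so this will finish the proof.

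Write $W=W^\sharp\oplus L^0$, where $L^0$ consists of the elements of degree $<e$ and $\dim W^\sharp=r$. Apply the proposition in degree $e-1$ to $L^0$, with $\eps/2$ in place of $\eps$. We get a space $L'$ and a dense set $E_2\sub E$. Consider the inequality
\begin{equation}\label{good-eq}
\dim\na(W^\sharp+L')(x)-\dim\na L'(x)\ge r-\eps c/2.
\end{equation}

\medskip

\noindent
{\bf Case 1}. Assume that \eqref{good-eq} holds on at least half of $E_2$. Then we take $E'$ to be the set of these points, and $L=W^\sharp+L'$.

\medskip

\noindent
{\bf Case 2}. Assume that \eqref{good-eq} fails on at least half of $E_2$. On this dense set we apply Lemma \ref{step-lem} to $W^\sharp$ and $L'$, with $r-\eps c/2$ in place of $r$ and $\eps/(4C)$ in place of $\eps$. Then we apply Corollary \ref{ideal-cor}(i) to the resulting space $W'$. This gives $W_e\sub\Pi_e+\fa$, where $\fa$ is generated by $O(c)$ forms of degrees $\le e$, at most $r-\eps c/4$ of which have degree $e$.

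If $\Pi_e\neq0$, each of the $r$ elements of a basis of $W_e$ is congruent modulo $\fa$ to the $p$th power of a form of degree $e/p<e$. We add these $r$ forms to the generators of $\fa$. Now $W_e\sub\fa$, and the observation gives the required replacement. \qed

\subsection{Proof of Theorem A for finite fields}

Assume first that $q$ is a square and is large in terms of $d$. We claim that
\begin{equation}\label{birch-eq}
\rk^S_\k(f)\le B\cdot c(f)+1,
\end{equation}
with $B$ depending only on $d$.

If $c(f)=0$ then $f\in\Pi_d$, and the claim is clear. Otherwise put $c=c(f)$, and let $W$ be spanned by the partial derivatives of $f$. By Lemma \ref{warning-lem}, the set $E=Z(W)(\k)$ is $8d^3$-dense. Apply Proposition \ref{reg-prop} with $e=d-1$ and $\eps=1/(2d)$, and pick $a\in E'$. Choose $L''\sub L$ mapping isomorphically onto $\na L(a)$. Let $Y$ be the germ of $Z(L'')$ at $a$, which has codimension $O(c)$, and set $f'=(f|_Y)_d$.

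Since $\na f(a)=0$, Lemma \ref{taylor-lem} shows that $f-f'\in\fa_d(Y)$. Thus $\rk^S_\k(f-f')=O(c)$.

On the other hand, $W\sub(L)$, and $L''$ has codimension $\le\eps c$ in $L$. So by the chain rule, the partial derivatives of $f|_Y$ lie in an ideal generated by at most $\eps c$ series without constant term. Their components of degree $d-1$ are the partial derivatives of $f'$. By Lemma \ref{height-lem},
$$c(f')\le(d-1)\eps c\le c/2.$$
Repeating the argument with $f'$ and summing the geometric series, we get \eqref{birch-eq}.

Finally, any finite field has an extension of degree bounded in terms of $d$ whose cardinality is a sufficiently large square. The number $c(f)$ does not change under field extensions, and $c(f)\le 2\rk^S_{\ov{\k}}(f)$. Together with \eqref{ext-eq} and \eqref{birch-eq}, this completes the proof of Theorem A. \qed

\end{document}
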